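\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\wN}{\widetilde N}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Invariant two-forms, closed geodesics and orbit equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study exact invariant two-forms of Anosov geodesic flows. To each closed
geodesic we attach a one dimensional cohomology class on a compact quotient of
its unstable leaf, and we show that a non-degenerate form makes this class
non-trivial. As an application, two negatively curved metrics whose geodesic
flows are $C^1$ orbit equivalent have proportional marked length spectra, and
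the flows are $C^1$ conjugate after a constant rescaling. In dimension at least
three this was known, by work of Hamenst\"adt, when the Anosov splitting is
$C^1$. We need no pinching and no regularity of the splitting.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq 3$, with a smooth
Riemannian metric $g$. The geodesic flow on the unit tangent bundle $SM$ is the
Reeb flow of the canonical contact form $\alpha$. We write $\iota(v)=-v$ for the
flip on $SM$.

A smooth flow $\vp^t$ on a closed manifold $N$, generated by a nowhere zero
vector field $X$, is \emph{Anosov} if there are an invariant splitting
$TN=E^s\oplus\R X\oplus E^u$ and constants $C,\lambda>0$ such that
$$
\|D\vp^t|_{E^s}\|\leq Ce^{-\lambda t},\qquad
\|D\vp^{-t}|_{E^u}\|\leq Ce^{-\lambda t},\qquad t\geq 0.
$$
We call $g$ Anosov if its geodesic flow is Anosov. Every metric of negative
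curvature has this property.

An \emph{orbit equivalence} between two flows is a homeomorphism that takes
oriented orbits onto oriented orbits. It is a \emph{conjugacy} if it also
preserves time. The geodesic flows of any two negatively curved metrics on $M$
are orbit equivalent \cite{Gr}, so a continuous orbit equivalence says nothing
about the lengths of closed geodesics. The problem we consider is whether a
differentiable one determines these lengths up to a common factor.

We show that it does. If an Anosov geodesic flow is $C^1$ orbit equivalent to the
geodesic flow of another metric, then the two flows are $C^1$ conjugate after one
of the metrics is multiplied by a constant (Theorem \ref{main}).

The problem is one about invariant forms. If $h$ is a $C^1$ orbit equivalence and
$\alpha'$ is the contact form of the second flow, then $h^*d\alpha'$ is a
continuous exact two-form, invariant under the first flow. On surfaces,
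transitivity shows at once that such a form is a constant multiple of $d\alpha$.
In higher dimensions Hamenst\"adt \cite{Ham} proved the same statement when the
Anosov splitting is $C^1$, which is the case if the curvature is strictly
$1/4$-pinched. In general the splitting is only H\"older continuous (see
\cite{Has}), and to our knowledge the problem on orbit equivalences has remained
open without a hypothesis of this kind. For diffeomorphisms, Gogolev and
Rodriguez Hertz \cite{GRH} conjecture that an Anosov symplectomorphism has no
non-zero continuous exact invariant two-form. They prove this generically and near
linear maps of $\mathbb T^4$, and Fang \cite{Fa} proved it for automorphisms of
nilmanifolds.

Our method has a parallel in the work of Saghin and Xia \cite{SX} on expanding
foliations, which builds on the asymptotic cycles of Schwartzman \cite{Sc}. They
use a closed form, non-degenerate along the leaves, to show that a foliation
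carries a non-trivial homology class. The growth rate of the leaves must then be
an eigenvalue of a fixed linear map, and so it cannot vary. Our argument has two similar
steps, taken one closed geodesic at a time. Take the unstable leaf of a closed geodesic,
remove the geodesic, and divide by the flow. The result is compact. The primitive
of an invariant two-form defines a cohomology class on it, and non-degeneracy of
the two-form makes this class non-zero. It follows that the average of a primitive
over a closed geodesic and its reverse is an eigenvalue of a fixed linear map.
Hence it is the same for all closed geodesics.

The argument always involves a geodesic together with its reverse. It shows that
an exact invariant form $\Omega$ with $\iota^*\Omega=-\Omega$ is a multiple of
$d\alpha$, which is enough for the problem above. It does not treat forms with
$\iota^*\Omega=\Omega$, and it does not apply to diffeomorphisms.

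Section 2 describes the flows and forms that we use. Section 3 constructs the
class attached to a closed orbit and proves that it is non-trivial. Section 4
identifies averages with eigenvalues. The applications to orbit equivalences and
time changes are in Section 5.

\section{Invariant forms}

It costs nothing to work with a class of flows somewhat larger than the geodesic
ones.

\begin{dfn}
A \emph{contact flow of geodesic type} is an Anosov flow $\vp^t$ on a closed
manifold $N$ which is the Reeb flow of a smooth contact form $\alpha$, and which
is orbit equivalent to the geodesic flow of an Anosov metric on a closed manifold
$M$ of dimension $n\geq 3$.
\end{dfn}

We fix such a flow, an orbit equivalence $H:SM\to N$, and a Riemannian metric on
$N$. The strong stable and unstable leaves are denoted by $W^s$ and $W^u$, and the
weak ones by $W^{cs}$ and $W^{cu}$. Let $\wN$ be the universal cover of $N$. Since
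$n\geq 3$, its deck group is $\Gamma=\pi_1(M)$.

The following facts are classical in negative curvature. For Anosov metrics see
\cite{Eb,Kl,Kn}. They pass from $SM$ to $N$ because an orbit equivalence preserves
the weak foliations.

\begin{enumerate}
\item[(a)] There are a sphere $S$ with an action of $\Gamma$, and equivariant maps
$x\mapsto x^-$ and $x\mapsto x^+$ from $\wN$ to $S$, which identify the space of
orbits in $\wN$ homeomorphically with the space of pairs of distinct points of
$S$.
\item[(b)] The weak stable leaves in $\wN$ are the level sets of $x^+$, and the
weak unstable leaves are the level sets of $x^-$. All of them are simply
connected. The map $y\mapsto y^+$ is a homeomorphism from $W^u(x)$ onto
$S\setminus\{x^-\}$.
\item[(c)] Every $\tau\neq 1$ in $\Gamma$ has exactly two fixed points $p,q\in S$,
and the quotient of $S\setminus\{p,q\}$ by $\langle\tau\rangle$ is compact. With
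the right labelling, $\tau$ moves the orbit $(p,q)$ forward and the orbit $(q,p)$
backward. The closed orbits of $\vp^t$, counted with multiplicity, correspond in
this way bijectively to the non-trivial conjugacy classes of $\Gamma$.
\item[(d)] The flow is transitive.
\end{enumerate}

If $\gamma$ is the closed orbit corresponding to $\tau$, we write $\bar\gamma$ for
the one corresponding to $\tau^{-1}$. For a geodesic flow, $\bar\gamma$ is the same
geodesic traversed in the opposite direction.

\begin{dfn}
A continuous one-form $\sigma$ on $N$ is \emph{admissible} if its distributional
derivative $d\sigma$ is a continuous two-form invariant under $\vp^t$. It is
\emph{non-degenerate} if moreover $d\sigma$ is non-degenerate on $E^s\oplus E^u$
at every point. The \emph{symmetric period} of $\sigma$ on a closed orbit $\gamma$
is
$$
P_\sigma(\gamma)=\int_\gamma\sigma+\int_{\bar\gamma}\sigma .
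$$
\end{dfn}

Admissible forms make up a vector space. The contact form $\alpha$ is
non-degenerate, and $P_\alpha>0$. Stokes' formula holds for an admissible form on
every Lipschitz two-chain, because mollification in a chart approximates both
$\sigma$ and $d\sigma$ uniformly.

If $v\in E^s$ and $w\in E^s\oplus\R X$, then
$d\sigma(v,w)=d\sigma(D\vp^tv,D\vp^tw)$, and this tends to zero as $t\to\infty$.
So $d\sigma$ vanishes on the weak stable leaves, and likewise on the weak unstable
leaves. We draw two consequences. First, $\sigma$ is non-degenerate exactly when
$d\sigma$ is a perfect pairing between $E^u$ and $E^s$. Second, if $x,y\in\wN$ lie
on one weak leaf, then the integral of the lift of $\sigma$ along a path from $x$
to $y$ in that leaf does not depend on the path. We denote it by $\sigma(x,y)$.

Let $y\in W^u(x)$ and $z\in W^s(x)$ be close to $x$ in their leaves. The local
leaves $W^{cs}(y)$ and $W^u(z)$ meet in a single point $x'$. Put
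$$
Q_\sigma(x;y,z)=\sigma(x,y)+\sigma(y,x')+\sigma(x',z)+\sigma(z,x).
$$
This is the integral of $\sigma$ around a quadrilateral, whose perimeter is at
most a constant times $d(x,y)+d(x,z)$. For $\sigma=\alpha$ it is the temporal
distance, and the next lemma is then well known (see \cite{Li}). We only need
quadrilaterals whose sides have equal size, and for these continuity of all the
data is enough. We write $\exp^u_x$ and $\exp^s_x$ for the exponential maps of the
strong leaves.

\begin{lem}\label{quad}
Let $\sigma$ be admissible. Then, as $\ep\to0$,
$$
Q_\sigma\big(x;\exp^u_x(\ep u),\exp^s_x(\ep a)\big)
=\ep^2\big(d\sigma_x(u,a)+o(1)\big),
$$
uniformly in $x$ and in the unit vectors $u\in E^u(x)$ and $a\in E^s(x)$.
\end{lem}

\begin{proof}
Use the exponential chart of $N$ at $x$, magnified by $\ep^{-1}$. The invariant
bundles are uniformly continuous. Hence, on bounded sets of this chart, the local
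leaves of each invariant foliation converge in the $C^1$ topology to affine
subspaces parallel to the corresponding subspace of $T_xN$. The points $y$ and $z$
converge to $u$ and $a$. By transversality $x'$ converges to $u+a$, which is the
intersection of $u+E^s(x)+\R X(x)$ with $a+E^u(x)$. We can therefore choose the
four sides of the quadrilateral, inside their leaves, so that they converge in
$C^1$ to the sides of the parallelogram with vertices $0,u,u+a,a$.

Let $D$ be the cone from the origin over the quadrilateral. Before magnification,
$D$ has area $O(\ep^2)$ and lies within $O(\ep)$ of $x$. By Stokes' formula
$Q_\sigma=\int_Dd\sigma$. Replacing $d\sigma$ by the constant form $d\sigma_x$
changes this integral by $o(\ep^2)$. The integral of the constant form, divided by
$\ep^2$, tends to its integral over the parallelogram, which is $d\sigma_x(u,a)$.
All the estimates are uniform, since $N$ is compact.
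\end{proof}

\section{The class carried by a closed orbit}

Fix an admissible form $\sigma$ and a closed orbit $\gamma$. Let $\tau$, $p$ and
$q$ be as in (c), and put $Y=S\setminus\{p,q\}$. Choose a point $e$ on the orbit
$(p,q)$ and a point $\bar e$ on the orbit $(q,p)$. By (a) and (b), $Y$ is the space
of orbits in $W^{cu}(e)$ other than the orbit of $e$.

Given $b\in Y$, choose $v$ on the orbit $(p,b)$ and $w$ on the orbit $(q,b)$. Then
$e$ and $v$ lie on a weak unstable leaf, $v$ and $w$ lie on a weak stable leaf, and
$w$ and $\bar e$ lie on a weak unstable leaf. Define
$$
G(b)=\sigma(e,v)+\sigma(v,w)+\sigma(w,\bar e).
$$
Moving $v$ or $w$ along its orbit changes two adjacent terms by opposite amounts,
so $G$ is well defined. For $\sigma=\alpha$, the increments of $G$ are the cross
ratios studied by Otal \cite{Ot}.

Suppose that $x$ lies on the orbit $(p,b)$, that $z\in W^s(x)$ lies on the orbit
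$(q,b)$, and that $y\in W^u(x)$. Suppose also that $y$ and $z$ are close to $x$ in
their leaves. The fourth corner $x'$ then lies on the orbit $(q,y^+)$. Computing
$G(b)$ with $x,z$ and $G(y^+)$ with $y,x'$, we get
\begin{equation}\label{incr}
G(y^+)-G(b)=Q_\sigma(x;y,z).
\end{equation}
For each $b\in Y$ there are such pairs $x,z$ at arbitrarily small distance. Indeed,
the two orbits lie in the same weak stable leaf, so they contain points $x_0$ and
$z_0$ of the same strong stable leaf. These points are distinct because $p\neq q$.
We set $x_t=\vp^tx_0$ and $z_t=\vp^tz_0$, and take $t$ large.

\begin{lem}\label{class}
The function $G$ is continuous, and $G(\tau b)=G(b)+P_\sigma(\gamma)$ for every
$b\in Y$.
\end{lem}

\begin{proof}
Given $b\in Y$ and a small $\delta>0$, choose $t$ so that $z_t$ is within $\delta$
of $x_t$ in the stable leaf. As $y$ ranges over the $\delta$-ball about $x_t$ in
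$W^u(x_t)$, the point $y^+$ fills a neighborhood of $b$, by (b). On this
neighborhood (\ref{incr}) gives $|G-G(b)|\leq C\delta$, with $C$ independent of
$\delta$. So $G$ is continuous.

Next compute $G(\tau b)$ with the points $\tau v$ and $\tau w$. The lift of
$\sigma$ is invariant under $\tau$, so
\begin{align*}
G(\tau b)&=\sigma(e,\tau e)+\sigma(\tau e,\tau v)+\sigma(\tau v,\tau w)
 +\sigma(\tau w,\tau\bar e)+\sigma(\tau\bar e,\bar e)\\
&=\sigma(e,\tau e)+G(b)+\sigma(\tau\bar e,\bar e).
\end{align*}
By (c), the orbit segments from $e$ to $\tau e$ and from $\tau\bar e$ to $\bar e$
both run forward. They project to $\gamma$ and to $\bar\gamma$.
\end{proof}

Thus $G$ is a multivalued function on the compact space $Y/\langle\tau\rangle$. It
defines a class in the first cohomology of this space, with period
$P_\sigma(\gamma)$. If $G$ were differentiable, non-degeneracy of $\sigma$ would
make $dG$ a closed one-form without zeros, and such a form cannot be exact. There
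is no reason for $G$ to be differentiable, but the conclusion survives.

\begin{prop}\label{nonzero}
If $\sigma$ is non-degenerate, then $G$ has no local maximum on $Y$. Consequently
$P_\sigma(\gamma)\neq0$ for every closed orbit $\gamma$.
\end{prop}

\begin{proof}
By compactness there is $\delta>0$ such that, for every $x$ and every unit vector
$a\in E^s(x)$, some unit vector $u\in E^u(x)$ has $d\sigma_x(u,a)\geq\delta$.

Fix $b\in Y$, and take $x_t$ and $z_t$ as above. For large $t$ we can write
$z_t=\exp^s_{x_t}(\ep_ta_t)$, where $a_t$ is a unit vector, $\ep_t>0$ and
$\ep_t\to0$. Choose a unit vector $u_t\in E^u(x_t)$ with
$d\sigma(u_t,a_t)\geq\delta$, and put $y_t=\exp^u_{x_t}(\ep_tu_t)$. By
(\ref{incr}) and Lemma \ref{quad},
$$
G(y_t^+)-G(b)\geq\ep_t^2\big(\delta+o(1)\big)>0
$$
for all large $t$. The backward flow contracts unstable leaves, so
$\vp^{-t}y_t\to x_0$. Hence $y_t^+=(\vp^{-t}y_t)^+\to b$, and $b$ is not a local
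maximum.

If $P_\sigma(\gamma)=0$, then by Lemma \ref{class} the function $G$ is continuous
and invariant under $\tau$. Since $Y/\langle\tau\rangle$ is compact and not empty,
$G$ attains a maximum. This is a contradiction.
\end{proof}

\section{Periods and eigenvalues}

Let $\eta$ be any admissible form. As in \cite{GRH}, we compare $d\eta$ with
$d\alpha$ through the endomorphism $A$ of $E^s\oplus E^u$ defined by
$$
d\eta(v,w)=d\alpha(Av,w).
$$
It is continuous and commutes with $D\vp^t$. The coefficients of its characteristic
polynomial are therefore continuous invariant functions, and by transitivity they
are constant. So the eigenvalues of $A$ form a finite set that does not depend on
the point.

\begin{thm}\label{periods}
For every admissible form $\eta$ there is a constant $c$ such that
$$
P_\eta(\gamma)=c\,P_\alpha(\gamma)
$$
for all closed orbits $\gamma$.
\end{thm}

\begin{proof}
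Put $\kappa(\gamma)=P_\eta(\gamma)/P_\alpha(\gamma)$. The admissible form
$\eta-\kappa(\gamma)\alpha$ has symmetric period zero on $\gamma$. By Proposition
\ref{nonzero} it fails to be non-degenerate, which means that $\kappa(\gamma)$ is
an eigenvalue of $A$. Hence $\kappa$ takes only finitely many values.

It remains to see that these values are dense in an interval. Let $\psi^t$ be the
geodesic flow on $SM$. For a continuous one-form $\sigma$ on $N$, let
$k_\sigma(v)$ be the integral of $\sigma$ along the orbit segment
$H(\psi^{[0,1]}v)$, and put $K_\sigma=k_\sigma+k_\sigma\circ\iota$. These are
continuous functions on $SM$, and $K_\alpha>0$.

Let $v$ be tangent to a closed geodesic of length $\ell$, let $\mu$ be the
invariant probability measure on its orbit, and let $\gamma$ be the image of this
orbit under $H$. Write $F(t)$ for the integral of $\sigma$ along
$H(\psi^{[0,t]}v)$. Then
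$$
\ell\int k_\sigma\,d\mu=\int_0^\ell\big(F(t+1)-F(t)\big)\,dt
=\int_0^1\big(F(t+\ell)-F(t)\big)\,dt=\int_\gamma\sigma .
$$
The same computation for $\iota_*\mu$ gives the integral over $\bar\gamma$.
Therefore
$$
\kappa(\gamma)=\frac{\int K_\eta\,d\mu}{\int K_\alpha\,d\mu}.
$$
The right hand side is a continuous function on the convex set of all
$\psi^t$-invariant probability measures, with the weak$^*$ topology. By a theorem
of Sigmund \cite{Si}, the measures supported on single closed orbits are dense in
this set. So the range of the function is both connected and finite, and it is a
single point.
\end{proof}

We say that $\eta$ is \emph{reversible} if $\int_\gamma\eta=\int_{\bar\gamma}\eta$
for every closed orbit $\gamma$. The canonical form of a Riemannian geodesic flow
is reversible, since its integral is the length.

For the next result we use Liv\v sic's theorem \cite{Lv}. It states that if a
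H\"older function has zero integral over every closed orbit of a transitive Anosov
flow, then it is the derivative along the flow of a H\"older function.

\begin{thm}\label{rigid}
Suppose that $\alpha$ is reversible. Then every reversible admissible form $\eta$
can be written as $\eta=c\,\alpha+dU$, where $c$ is a constant and $U$ is a $C^1$
function.
\end{thm}

\begin{proof}
By Theorem \ref{periods} and reversibility, $\sigma=\eta-c\,\alpha$ has zero
integral over every closed orbit. We must show that $\sigma$ is the differential
of a $C^1$ function.

We may assume that $\sigma$ is H\"older. Indeed, Hodge theory and elliptic
regularity give a primitive of the bounded exact form $d\sigma$ that belongs to
$W^{1,r}$ for all $r<\infty$, and hence is H\"older. The difference between
$\sigma$ and this primitive is continuous and closed. It is thus the sum of a
smooth form and the differential of a $C^1$ function, and we subtract this
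differential from $\sigma$.

Liv\v sic's theorem, applied to $\sigma(X)$, gives a continuous function $U$ such
that
\begin{equation}\label{cob}
\sigma(x,y)=U(y)-U(x)
\end{equation}
whenever $x$ and $y$ are on the same orbit. If $y\in W^s(x)$, it follows that the
difference of the two sides of (\ref{cob}) is unchanged when $(x,y)$ is replaced by
$(\vp^tx,\vp^ty)$. This difference tends to zero as $t\to\infty$, so it is zero.
The same argument with $t\to-\infty$ applies to $y\in W^u(x)$. Hence (\ref{cob})
holds on every weak leaf.

In particular $Q_\sigma$ vanishes identically. By Lemma \ref{quad}, $d\sigma$
vanishes on $E^u\times E^s$. It also vanishes on the weak leaves, so $d\sigma=0$.
Locally, then, $\sigma=dV$ for a $C^1$ function $V$. By (\ref{cob}), $V-U$ is
constant along the local weak stable and weak unstable leaves, so it is locally
constant. Thus $U$ is $C^1$ and $\sigma=dU$.
\end{proof}

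\begin{cor}\label{flip}
Let $g$ be an Anosov metric. If $\Omega$ is a continuous exact two-form on $SM$,
invariant under the geodesic flow, and $\iota^*\Omega=-\Omega$, then $\Omega$ is a
constant multiple of $d\alpha$.
\end{cor}

\begin{proof}
As above, $\Omega$ has a continuous primitive $\eta_0$. The form
$\eta=(\eta_0-\iota^*\eta_0)/2$ is also a primitive, and $\iota^*\eta=-\eta$. The
flip takes $\gamma$ to $\bar\gamma$ and reverses its orientation. So $\eta$ is
reversible, and Theorem \ref{rigid} applies.
\end{proof}

\section{Orbit equivalences and time changes}

We now pull back a second contact form. The orbit equivalence is required to be
$C^1$, but nothing is required of its inverse.

\begin{prop}\label{equiv}
Let $\vp^t$ be a contact flow of geodesic type on $N$. Let $\vp'^{\,t}$ be the
Reeb flow of a smooth contact form $\alpha'$ on $N'$, and let $h:N\to N'$ be an
orbit equivalence of class $C^1$. Then $h^*\alpha'$ is admissible, and there is
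$c>0$ such that
$$
\int_{h(\gamma)}\alpha'+\int_{h(\bar\gamma)}\alpha'
=c\left(\int_\gamma\alpha+\int_{\bar\gamma}\alpha\right)
$$
for every closed orbit $\gamma$.
\end{prop}

\begin{proof}
The form $\eta=h^*\alpha'$ is continuous. Approximating $h$ by smooth maps in the
$C^1$ topology, we see that $d\eta=h^*d\alpha'$, which is continuous as well. The
vector $Dh(X)$ is a multiple of the Reeb field $X'$ of $\alpha'$, so the
contraction of $d\eta$ with $X$ is zero. By Cartan's formula for distributions, the
Lie derivative of $d\eta$ along $X$ is zero. So $\eta$ is admissible, and Theorem
\ref{periods} gives the identity. Its left hand side is positive, hence $c>0$.
\end{proof}

\begin{thm}\label{main}
Let $g$ be an Anosov metric on a closed manifold $M$ of dimension $n\geq3$, and let
$g'$ be a Riemannian metric on a closed manifold $M'$. Denote the geodesic flows by
$\vp^t$ and $\vp'^{\,t}$. Suppose that $h:SM\to SM'$ is an orbit equivalence of
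class $C^1$. Then there are a constant $c>0$ and a $C^1$ function $U$ on $SM$ such
that
$$
\hat h(v)=\vp'^{\,-U(v)}\big(h(v)\big)
$$
is a $C^1$ diffeomorphism, and
$$
\hat h^*\alpha'=c\,\alpha,\qquad
\hat h\circ\vp^t=\vp'^{\,ct}\circ\hat h\quad\text{for all }t\in\R.
$$
In particular, the $g'$-length of $h(\gamma)$ is $c$ times the $g$-length of
$\gamma$, for every closed geodesic $\gamma$.
\end{thm}

\begin{proof}
The dimension of $M'$ is also $n\geq3$, so $\pi_1(SM')=\pi_1(M')$. Hence the
reverse of the closed geodesic $h(\gamma)$ is a closed orbit that is freely
homotopic in $SM'$ to the inverse of the loop $h(\gamma)$. The closed orbit
$h(\bar\gamma)$ has the same property. By (c), transported by $h$, a free homotopy
class of $SM'$ contains at most one closed orbit. So $h(\bar\gamma)$ is the reverse
of $h(\gamma)$, and the two have the same length.

This says that the admissible form $h^*\alpha'$ is reversible. By Theorem
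\ref{rigid},
$$
h^*\alpha'=c\,\alpha+dU,
$$
and $c>0$ because the periods of $h^*\alpha'$ are positive. Define $\hat h$ with
this function $U$. The flow $\vp'^{\,t}$ preserves $\alpha'$, and $\alpha'(X')=1$.
Therefore
$$
\hat h^*\alpha'=h^*\alpha'-dU=c\,\alpha .
$$
The map $\hat h$ sends each orbit into an orbit, so $D\hat h(X)$ is a multiple of
$X'$. Evaluating $\alpha'$ on it gives $D\hat h(X)=cX'$, which is the conjugacy
relation.

Finally, $\hat h$ pulls back $\alpha'\wedge(d\alpha')^{n-1}$ to
$c^n\,\alpha\wedge(d\alpha)^{n-1}$. So it is a local diffeomorphism, and hence a
covering map. It is homotopic to the homeomorphism $h$, so the covering has one
sheet.
\end{proof}

The same proof works if $g'$ is a reversible Finsler metric. For a non-reversible
one, Proposition \ref{equiv} still determines the sum of the lengths of the two
closed geodesics in each pair of inverse classes.

The metrics $c^2g$ and $g'$ in Theorem \ref{main} have the same marked length
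spectrum. So $g$ and $g'$ are homothetic in every situation where the marked length
spectrum is known to determine the metric, for example in the local setting of
Guillarmou and Lefeuvre \cite{GL}.

Our second application concerns changes of speed along the geodesics.

\begin{cor}
Let $g$ be an Anosov metric, and let $\rho$ be a smooth positive function on $SM$
with $\rho\circ\iota=\rho$. Suppose that the sum of the strong stable and strong
unstable bundles of the Anosov flow generated by $X/\rho$ is of class $C^1$. Then
$\rho=c+XU$ for a constant $c$ and a $C^1$ function $U$.
\end{cor}

\begin{proof}
Let $\eta$ be the one-form that vanishes on this sum and has $\eta(X)=\rho$. It is
$C^1$ and invariant under the flow of $X/\rho$. By Cartan's formula the contraction
of $d\eta$ with $X$ is zero, so $\eta$ is admissible. It is reversible because
$\rho\circ\iota=\rho$. Theorem \ref{rigid} gives $\eta=c\,\alpha+dU$, and we
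evaluate both sides on $X$.
\end{proof}

Every continuous exact invariant two-form of an Anosov geodesic flow is the sum of
one that is reversed by the flip and one that is preserved by it. Corollary
\ref{flip} determines the first summand. The second has a primitive whose symmetric
periods all vanish, so our argument gives no information about it. Hamenst\"adt's
theorem shows that it is zero when the splitting is $C^1$, and we leave the general
case open.

\begin{ques}
Let $\Omega$ be a continuous exact two-form, invariant under an Anosov geodesic flow
and under the flip. Must $\Omega$ vanish?
\end{ques}

\end{document}
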